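\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\nc}{\newcommand}
\nc{\G}{\mathsf{G}} \nc{\K}{\mathsf{K}} \nc{\Hh}{\mathsf{H}} \nc{\Ll}{\mathsf{L}}
\nc{\Rr}{\mathsf{R}} \nc{\T}{\mathsf{T}} \nc{\Zz}{\mathsf{Z}}
\nc{\Gl}{\mathsf{GL}} \nc{\Sl}{\mathsf{SL}} \nc{\Sp}{\mathsf{Sp}}
\nc{\ggo}{\mathfrak{g}} \nc{\fg}{\mathfrak{f}} \nc{\ngo}{\mathfrak{n}} \nc{\kg}{\mathfrak{k}}
\nc{\mg}{\mathfrak{m}} \nc{\bg}{\mathfrak{b}} \nc{\rg}{\mathfrak{r}} \nc{\hg}{\mathfrak{h}}
\nc{\tg}{\mathfrak{t}} \nc{\ug}{\mathfrak{u}} \nc{\dg}{\mathfrak{d}} \nc{\ag}{\mathfrak{a}}
\nc{\pg}{\mathfrak{p}} \nc{\sg}{\mathfrak{s}} \nc{\lgo}{\mathfrak{l}} \nc{\zg}{\mathfrak{z}}
\nc{\cg}{\mathfrak{c}} \nc{\slg}{\mathfrak{sl}}
\nc{\fca}{\mathcal{F}} \nc{\cca}{\mathcal{C}} \nc{\oca}{\mathcal{O}} \nc{\sca}{\mathcal{S}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}}
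\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14}
\nc{\eps}{\varepsilon} \nc{\sym}{{\rm sym}}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}} \nc{\Aut}{\operatorname{Aut}}
\nc{\Der}{\operatorname{Der}} \nc{\End}{\operatorname{End}} \nc{\tr}{\operatorname{tr}}
\nc{\Ric}{\operatorname{Ric}} \nc{\ric}{\operatorname{ric}} \nc{\Id}{\operatorname{Id}}
\nc{\diag}{\operatorname{diag}} \nc{\Span}{\operatorname{span}} \nc{\mmm}{\operatorname{m}}
\nc{\kf}{\operatorname{B}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corintro}[teointro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
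\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Lie groups acting cocompactly with negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to local isomorphism, the connected Lie groups which act effectively, isometrically and cocompactly on a manifold with negative Ricci curvature. The only obstructions are compact simple ideals and filtrations by ideals with vanishing weighted trace. The same criterion decides which solvable Lie groups admit a left-invariant metric with negative Ricci curvature. It also decides this for all Lie groups whose Levi factor is split and different from $\Sl_2(\RR)$. The proofs rely on the maximum principle, convex functions of a moment map and two rescaling limits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

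\section{Introduction}

Let $(M^n,g)$ be a complete Riemannian manifold with negative Ricci curvature, and let $\G$ be a non-trivial connected Lie group of isometries acting \emph{cocompactly}, in the sense that the translates of some compact set cover $M$. By a theorem of Bochner \cite{Boc46}, $\G$ is not compact. For proper actions, B\"ohm and Lafuente showed that if $\G$ is unimodular, then it is semisimple \cite[Thm.~4.1]{BL23b}. In this article we find all the groups which occur.

A \emph{filtration} of a real Lie algebra $\ggo$ is a decreasing, left-continuous family $\fca=(\fg_t)_{t>0}$ of ideals of $\ggo$, with $[\fg_s,\fg_t]\subset\fg_{s+t}$ and $\fg_t=0$ for large $t$. Its \emph{character} is the linear form
\[
   \chi_\fca(X):=\int_0^\infty \tr\big(\ad X|_{\fg_t}\big)\,dt,\qquad X\in\ggo .
\]
We call $\ggo$ \emph{stable} if no non-zero filtration has vanishing character.

\begin{teointro}\label{thm_groups}
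For a non-zero real Lie algebra $\ggo$ the following are equivalent:
\begin{enumerate}[(i)]
\item A connected Lie group with Lie algebra $\ggo$ acts effectively, isometrically and cocompactly on a complete manifold with negative Ricci curvature.
\item A connected Lie group with Lie algebra $\ggo$ acts effectively, isometrically and transitively on a manifold with negative Ricci curvature which is diffeomorphic to a Euclidean space.
\item $\ggo$ is stable and has no compact simple ideals.
\end{enumerate}
\end{teointro}

Nothing is assumed about the orbit types, and the actions need not be proper (see Remark \ref{rem_proper}). Stability amounts to the solvability of a finite system of strict linear inequalities (Proposition \ref{prop_gordan}). A unimodular Lie algebra is stable if and only if it is semisimple, so Theorem \ref{thm_groups} contains the result quoted above, as well as Dotti's theorem for transitive actions \cite{Dot88}.

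For Einstein metrics, a proper cocompact action forces $M$ to be the product of a homogeneous and a compact manifold. This was proved in \cite{BL23b} for unimodular groups, following the solution of the Alekseevskii conjecture \cite{BL23a}, and by Martinez Wagner in general \cite{MW26}. Negative Ricci curvature is an open condition and implies no splitting. Theorem \ref{thm_groups} shows that, at the level of groups, one can still pass from cocompact to transitive actions.

Our second result concerns the problem, going back to Milnor's survey \cite{Mil76}, of deciding which Lie groups carry a left-invariant metric with negative Ricci curvature. For positive Ricci curvature the answer is in \cite{Mil76}, and for negative sectional curvature it is due to Heintze \cite{Hei74}.

\begin{teointro}\label{thm_leftinv}
Let $\G$ be a connected Lie group which is solvable, or whose Levi factor is split and not locally isomorphic to $\Sl_2(\RR)$. Then $\G$ admits a left-invariant metric with negative Ricci curvature if and only if its Lie algebra is stable.
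\end{teointro}

In particular, $\Sl_2(\RR)$ is locally the only split semisimple Lie group without such a metric; that it has none is shown in \cite{Mil76}. Examples on $\Sl_n(\RR)$, $n\geq3$, and on many other simple groups were constructed in \cite{LD82,DLM84}. The split groups $\Sp(4,\RR)$ and $\G_2$ were among the cases left open, see \cite{DL19,LW22}. Theorem \ref{thm_leftinv} also applies to $\Sl_2(\RR)\times\Sl_2(\RR)$, although neither factor admits such a metric.

For a solvable Lie algebra with nilradical $\ngo$, Nikolayevsky and Nikonorov \cite{NN15} proved that it is sufficient that some $\ad Y$ has only eigenvalues with positive real part on $\ngo$, and that the same condition on the centre of $\ngo$ is necessary. Complete answers were obtained for abelian, Heisenberg and filiform nilradicals \cite{NN15,Nik16}. They asked whether the answer is always given by linear inequalities, determined by $\ngo$, on the real parts of the eigenvalues of some $\ad Y$. Der\'e, Lauret and Will studied this question by means of the moment map \cite{DL19,LW22}. It was conjectured in \cite{LW22} that the relevant derivations form an open convex cone, and Guti\'errez \cite{Gut22} verified this for $\dim\ngo\le5$ and for Heisenberg and standard filiform algebras. We obtain an affirmative answer for every nilradical:

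\begin{corintro}\label{cor_cone}
Let $\ngo\ne0$ be a nilpotent Lie algebra and $\dg$ a maximal abelian algebra of $\RR$-diagonalisable derivations of $\ngo$. There is an open convex polyhedral cone $\cca(\ngo)\subset\dg$, possibly empty, with the following property. A solvable Lie algebra $\ggo$ with nilradical $\ngo$ admits an inner product with negative Ricci curvature if and only if, for some $Y\in\ggo$, the hyperbolic part of $\ad Y|_\ngo$ is $\Aut(\ngo)$-conjugate to an element of $\cca(\ngo)$.
\end{corintro}

Together with Lohkamp's theorem \cite{Loh94}, our results also settle the existence of invariant metrics for a given action:

\begin{corintro}\label{cor_actions}
Let a simply-connected solvable Lie group $\G$ act smoothly, properly and cocompactly on a connected manifold $M$, with $\dim M-\dim\G\geq3$. Then $M$ admits a $\G$-invariant metric with negative Ricci curvature if and only if the Lie algebra of $\G$ is stable.
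\end{corintro}

Theorem \ref{thm_groups} has no exceptions, but we do not solve Milnor's problem for all Levi factors. Stability is always necessary, and it is sufficient whenever the Levi factor itself has a left-invariant metric with negative Ricci curvature (Proposition \ref{prop_levi}). The case of $\Sl_2(\CC)$, for instance, remains undecided. For examples with compact Levi factor see \cite{Wil17}.

Let us describe the proofs. For the necessity of stability we adapt the argument of \cite{BL23b}, where the maximum principle is applied to a weighted volume density of the orbits of the nilradical, with weights coming from Lauret's work \cite{Lau10}. We attach such a density to every filtration. Its logarithm is strictly subharmonic, and it is $\G$-invariant if the character vanishes.

The main point is that there are no further obstructions. By linear programming duality, stability provides an element $Y$ on which all the characters are positive. Let $D$ be the hyperbolic part of $\ad Y$. Following \cite{DL19}, we look for a metric on $\ngo$ with $\Ric_\ngo<D$. We find it by minimising a function of Kempf--Ness type \cite{KN79}, whose slopes at infinity are the numbers $\chi_\fca(Y)$. A second minimisation, a variant of the Kirwan--Ness method \cite{Kir84,Nes84}, then removes the nilpotent part of $\ad Y$ in a limit without losing the inequality. This yields negative Ricci curvature on the ideal $\RR Y\oplus\ngo$. We extend the metric to the whole group by choosing the horizontal space in a divergence-free gauge and making the base large. Finally, on a split semisimple group we shrink the standard metric in one regular direction. This allows us to cancel the indefinite part of the Killing form in the Ricci tensor by an arbitrarily small perturbation.

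Filtrations are studied in \S\ref{sec_filt}, and the necessity of stability is proved in \S\ref{sec_nec}. The two minimisation arguments occupy \S\ref{sec_nil}. We prove Theorem \ref{thm_groups} in \S\ref{sec_ext}, and Theorem \ref{thm_leftinv} and the corollaries in \S\ref{sec_left}. Appendix \ref{app} collects the curvature formulas and the Lie theory that we use.

Throughout, $\rg$ and $\ngo$ denote the radical and the nilradical of $\ggo$. We write $\ric$ for the Ricci tensor, $\Ric$ for the Ricci endomorphism, $E^*$ for the transpose of an endomorphism $E$ and $E^\sym$ for its symmetric part.

\section{Filtrations and their characters}\label{sec_filt}

The aim of this section is to express stability by finitely many linear inequalities. The terms $\fg_t$ of a filtration $\fca$ are nilpotent ideals, so they lie in $\ngo$, and we put $\fg_0:=\ngo$. A basis $\{e_a\}$ of $\ngo$ is \emph{adapted} to $\fca$, with \emph{degrees} $d_a\geq0$, if $\fg_t=\Span\{e_a: d_a\geq t\}$ for all $t$. Every inner product on $\ngo$ has an orthonormal adapted basis. Writing $[e_a,e_b]=\sum_c c_{abc}\,e_c$, we have
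\begin{equation}\label{eqn_deg}
   c_{abc}\neq0\quad\Longrightarrow\quad d_c\geq d_a+d_b .
\end{equation}
For an endomorphism $E$ of $\ngo$ preserving $\fca$ we also write
\begin{equation}\label{eqn_chi}
   \chi_\fca(E):=\int_0^\infty\tr\big(E|_{\fg_t}\big)\,dt=\sum_a d_a\,E_{aa}.
\end{equation}
The character of a filtration vanishes on $\ngo$ and on $[\ggo,\ggo]$.

\begin{definition}
An element $Y\in\rg$ is \emph{admissible} if $\chi_\fca(Y)>0$ for every non-zero filtration $\fca$ of $\ggo$.
\end{definition}

\begin{proposition}\label{prop_gordan}
There are finitely many non-zero filtrations of $\ggo$, with characters $\chi_1,\dots,\chi_k$, such that the characters of non-zero filtrations are precisely the combinations of the $\chi_j$ with non-negative coefficients, not all zero. Consequently, the admissible elements form an open convex polyhedral cone in $\rg$, and this cone is non-empty if and only if $\ggo$ is stable.
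\end{proposition}

\begin{proof}
Any filtration can be refined to a composition series $\ngo=V_1\supset\dots\supset V_r\supset V_{r+1}=0$ of the $\ggo$-module $\ngo$. The filtrations refined by a given series correspond to the vectors $(d_1,\dots,d_r)$ with
\[
   0\le d_1\le\dots\le d_r,\qquad d_{l(i,j)}\geq d_i+d_j\quad\text{whenever }[V_i,V_j]\neq0 ,
\]
where $l(i,j)$ is the largest $l$ with $[V_i,V_j]\subset V_l$. The character is then $X\mapsto\sum_i d_i\tr(\ad X|_{V_i/V_{i+1}})$. These vectors form a polyhedral cone, which has finitely many generators. By the Jordan--H\"older theorem, the numbers $l(i,j)$ and the traces on the factors take only finitely many values as the series varies. Hence finitely many characters generate all the others.

It remains to see that positive multiples and sums of characters are characters. For multiples, rescale the parameter $t$. Given filtrations $\fca$ and $\fca'$, put
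\[
   \fg''_t:=\sum_{s,s'\geq0,\ s+s'\geq t}\fg_s\cap\fg'_{s'} .
\]
This is a filtration. Two flags always have a common adapted basis, and such a basis is adapted to $\fca''$ with degrees $d_a+d_a'$. So $\fca''\neq0$ if $\fca\ne0$, and $\chi_{\fca''}=\chi_\fca+\chi_{\fca'}$ by \eqref{eqn_chi}.

Thus $\ggo$ is stable if and only if no non-trivial non-negative combination of the $\chi_j$ vanishes. By Gordan's alternative, this holds if and only if $\chi_j(Y)>0$ for all $j$ and some $Y\in\ggo$. As the characters vanish on a Levi factor, $Y$ may be taken in $\rg$.
\end{proof}

We need one known filtration, which comes from the stratification of the variety of nilpotent Lie algebras.

\begin{lemma}[{\cite{Lau10}, \cite[\S4]{BL18}}]\label{lem_beta}
A nilpotent Lie algebra $\ngo\neq0$ has a non-zero filtration $\fca$, preserved by all derivations, such that $\chi_\fca(E)=\tr E$ for all $E\in\Der(\ngo)$.
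\end{lemma}

For abelian $\ngo$ one takes all degrees equal to $1$. In general the degrees are the eigenvalues of the positive definite endomorphism $\beta^+=\Id+\beta/\tr\beta^2$ used in \cite[\S3.4]{BL23b}. Condition \eqref{eqn_deg} says that the bracket is correctly gauged, and the derivations lie in the parabolic subalgebra of $\beta$ and are orthogonal to $\beta$.

Since $\ggo/\ngo$ is reductive, $\tr\ad X=\tr(\ad X|_\ngo)$ for all $X\in\ggo$. Hence:

\begin{corollary}\label{cor_trace}
If $\ngo\neq0$, then $\tr\ad Y>0$ for every admissible $Y$. In particular, a unimodular Lie algebra is stable if and only if it is semisimple.
\end{corollary}

Notice also that a stable Lie algebra has trivial centre. Indeed, putting $\fg_t$ equal to the centre for $t\le1$, and to zero for $t>1$, defines a filtration with vanishing character.

\section{Negative Ricci curvature and cocompact symmetry}\label{sec_nec}

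Here we prove the implication (i)$\Rightarrow$(iii) of Theorem \ref{thm_groups}, under a weaker curvature assumption.

\begin{theorem}\label{thm_nec}
Let a connected Lie group $\G$ act effectively, isometrically and cocompactly on a connected Riemannian manifold $(M,g)$. If the Ricci curvature is negative in the directions tangent to the orbits, then $\ggo$ is stable and has no compact simple ideals.
\end{theorem}

We regard $\ggo$ as a Lie algebra of Killing fields. By cocompactness, every continuous $\G$-invariant function attains its maximum. For $U\in\ggo$, Bochner's formula reads
\begin{equation}\label{eqn_boch}
   \unm\Delta|U|^2=|\nabla U|^2-\ric(U,U).
\end{equation}

\begin{lemma}\label{lem_free}
The Lie algebra $\ggo$ has trivial centre and no compact simple ideals. Moreover, the non-zero elements of $\ngo$ vanish nowhere.
\end{lemma}

\begin{proof}
The centre, and any compact simple ideal, carries an $\Ad(\G)$-invariant inner product. If such an ideal is non-zero and $\{U_a\}$ is an orthonormal basis, then $\sum_a|U_a|^2$ is $\G$-invariant and has a positive maximum. This contradicts \eqref{eqn_boch}.

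Let $U\in\ngo$ vanish at $p$. Its flow preserves the inner product $|X_p|^2+|(\nabla X)_p|^2$ on $\ggo$, so $\ad U$ is skew-symmetric. Being nilpotent, it is zero. Hence $U$ is central, and $U=0$.
\end{proof}

For an ideal $\fg\subset\ngo$ of $\ggo$ with basis $U_1,\dots,U_k$ let $v_\fg:=|U_1\wedge\dots\wedge U_k|$, and let $v_0:=1$. By Lemma \ref{lem_free} this function is smooth and positive. A change of basis multiplies it by a constant, and
\begin{equation}\label{eqn_equiv}
   v_\fg(x\cdot p)=\big|\det\Ad(x)|_\fg\big|^{-1}\,v_\fg(p),\qquad x\in\G,\ p\in M.
\end{equation}

\begin{lemma}\label{lem_lap}
Let $\{U_a\}$ be a basis of $\ngo$ which is orthonormal at $p$, with structure constants $c_{abc}$, and suppose that $\fg=\Span\{U_a:a\in I\}$. Then, at $p$,
\[
   \Delta\log v_\fg\;\geq\;-\sum_{a\in I}\ric(U_a,U_a)+\unc\sum_{a,b\notin I,\ c\in I}c_{abc}^2-\unc\sum_{a,b,c\in I}c_{abc}^2 .
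\]
\end{lemma}

\begin{proof}
Until the last step, all indices lie in $I$. The Killing equation gives $\nabla\la U_a,U_b\ra=-\nabla_{U_a}U_b-\nabla_{U_b}U_a$. Differentiating $\log v_\fg=\unm\log\det(\la U_a,U_b\ra)$ twice and using \eqref{eqn_boch}, we obtain at $p$
\[
   \Delta\log v_\fg+\sum_a\ric(U_a,U_a)=\sum_a|\nabla U_a|^2-\unm\sum_{a,b}|\nabla_{U_a}U_b+\nabla_{U_b}U_a|^2 .
\]
Split $T_pM$ into the vertical space $\Span\{U_a:a\in I\}$ and its horizontal complement. The horizontal part of $\nabla_{U_a}U_b$ is symmetric in $a,b$. Therefore its contribution to the second sum cancels the two off-diagonal blocks of the skew-symmetric maps $\nabla U_a$ in the first.

By \cite[(7.27)]{Bes87}, the vertical components are
\begin{equation}\label{eqn_koszul}
   \Gamma_{abc}:=\la\nabla_{U_a}U_b,U_c\ra=\unm(c_{abc}+c_{acb}+c_{bca}).
\end{equation}
They contribute
\[
   -\sum\Gamma_{abc}\Gamma_{bac}=\unc\sum c_{abc}^2-\unc\sum(c_{acb}+c_{bca})^2=-\unc\sum c_{abc}^2 ,
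\]
because $\sum_{a,b}c_{acb}c_{bca}=\tr(\ad U_c|_\fg)^2=0$.

The horizontal blocks of the $\nabla U_c$ remain. For $c\in I$ and $a,b\notin I$, formula \eqref{eqn_koszul} gives $\la\nabla_{U_a}U_c,U_b\ra=\unm c_{abc}$, since $\fg$ is an ideal. Discarding their other entries yields the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_nec}]
By Lemma \ref{lem_free}, only stability remains to be shown. Let $\fca$ be a non-zero filtration. Fix a basis of each of the finitely many ideals $\fg_t$ and put
\[
   u:=\int_0^\infty\log v_{\fg_t}\,dt .
\]
Given $p\in M$, choose an adapted basis $\{U_a\}$ which is orthonormal at $p$, and integrate the estimate of Lemma \ref{lem_lap} over $t$. By \eqref{eqn_deg}, a non-zero $\unc c_{abc}^2$ appears with the total coefficient
\[
   \big(d_c-\max(d_a,d_b)\big)-\min(d_a,d_b)=d_c-d_a-d_b\geq0 .
\]
Hence $\Delta u\geq-\sum_ad_a\ric(U_a,U_a)>0$ at $p$. If $\chi_\fca=0$, then $u$ is $\G$-invariant by \eqref{eqn_equiv}. It then has a maximum, which is impossible.
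\end{proof}

\section{The Ricci curvature of the nilradical}\label{sec_nil}

This section contains the main existence result, Proposition \ref{prop_core}. Let $\ngo\neq0$ be a nilpotent Lie algebra with bracket $\mu$. We are given:
\begin{itemize}
\item an $\RR$-diagonalisable derivation $D$;
\item derivations $R_1,\dots,R_m$ commuting with $D$;
\item a compact subgroup $\K\le\Aut(\ngo)$ commuting with $D$ and with all $R_i$.
\end{itemize}
Fix a $\K$-invariant inner product on $\ngo$ for which $D$ is symmetric. Let $\Zz\le\Gl(\ngo)$ be the centraliser of $D$ and $\K$, and let $\sca$ be the space of symmetric endomorphisms commuting with $D$ and $\K$. By the polar decomposition, every element of $\Zz$ is the product of an orthogonal element of $\Zz$ and an element of $\exp(\sca)$.

The group $\Gl(\ngo)$ acts on $(\Lambda^2\ngo^*\otimes\ngo)\oplus\End(\ngo)^m$ by change of basis. We denote the infinitesimal action of $T\in\End(\ngo)$ by $T\cdot y$; its adjoint is the action of $T^*$. Let
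\[
   x:=(\mu,R_1,\dots,R_m),\qquad \oca:=\overline{\Zz\cdot x}.
\]
Every $y=(\nu,Q_1,\dots,Q_m)\in\oca$ consists of a nilpotent Lie bracket and derivations of it. Moreover, $y$ is fixed by $\K$, and $D\cdot y=0$. Put
\[
   \mmm(y):=\Ric_\nu+\unc\sum_i[Q_i,Q_i^*].
\]
By \eqref{eqn_moment},
\begin{equation}\label{eqn_mm}
   \tr\big(\mmm(y)\,T\big)=\unc\la T\cdot y,y\ra\qquad\text{for all }T\in\End(\ngo).
\end{equation}
It follows that $\mmm(y)\in\sca$. Indeed, $\mmm$ is equivariant under orthogonal maps, so $\mmm(y)$ commutes with $\K$. It commutes with $D$ because $4\tr(\mmm(y)[D,T])=\la T\cdot y,D\cdot y\ra=0$ for all $T$.

\begin{proposition}\label{prop_core}
Assume that $\chi_\fca(D)>0$ for every non-zero filtration $\fca$ of $\ngo$ which is preserved by $D,R_1,\dots,R_m$. Then there exists $(\nu,Q_1,\dots,Q_m)\in\oca$ with
\[
   \Ric_\nu<D\qquad\text{and}\qquad\sum_i[Q_i,Q_i^*]=0 .
\]
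\end{proposition}

We start by solving the inequality for $\mmm$.

\begin{lemma}\label{lem_KN}
Under the assumption of Proposition \ref{prop_core}, there exists $q\in\Zz$ with $\mmm(q\cdot x)<D$.
\end{lemma}

\begin{proof}
Let $\ngo^\lambda$ denote the eigenspaces of $D$. On $\Zz$ consider the function
\[
   \Phi(q):=\unc|q\cdot x|^2+\tr(qq^*)-2\sum_\lambda\lambda\,\log\big|\det q|_{\ngo^\lambda}\big| .
\]
It is invariant under left multiplication by orthogonal elements of $\Zz$. For $T\in\sca$, \eqref{eqn_mm} gives
\begin{equation}\label{eqn_dPhi}
   \tfrac{d}{dt}\big|_{0}\,\Phi(e^{tT}q)=2\tr\big((\mmm(q\cdot x)+qq^*-D)\,T\big).
\end{equation}

Let $T\in\sca$ be non-zero. The function $t\mapsto\Phi(e^{-tT})$ is the sum of $2t\tr(DT)$ and of exponentials with non-negative coefficients, so it is convex. We claim that it tends to $+\infty$ as $t\to\infty$. This is clear if one of the exponentials grows, so suppose that none does. Choose an orthonormal eigenbasis of $T$, with eigenvalues $d_a$. The term $\tr(qq^*)$ shows that $d_a\geq0$ for all $a$. The term $|q\cdot x|^2$ shows that \eqref{eqn_deg} holds, and that $(R_i)_{ca}\neq0$ only if $d_c\geq d_a$. Thus the $d_a$ are the degrees of a non-zero filtration $\fca$ of $\ngo$ which is preserved by $D$ and the $R_i$. Then $\tr(DT)=\chi_\fca(D)>0$, and the claim follows.

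In particular, for each unit vector $T\in\sca$ there is a $t>0$ with $\Phi(e^{-tT})>\Phi(\Id)+1$, and this inequality persists for nearby $T$. By convexity and compactness of the unit sphere, $\Phi(e^{T})\to\infty$ as $|T|\to\infty$. Hence $\Phi$ attains its minimum at some $q\in\Zz$. Since $\mmm(q\cdot x)+qq^*-D\in\sca$, \eqref{eqn_dPhi} yields $\mmm(q\cdot x)=D-qq^*<D$.
\end{proof}

\begin{lemma}\label{lem_bounded}
The set $\{y\in\oca:\mmm(y)\le D\}$ is compact.
\end{lemma}

\begin{proof}
The set is closed. If it contains an unbounded sequence $y_j$, then $y_j/|y_j|$ subconverges to a unit vector $y=(\nu,Q_1,\dots,Q_m)$. As $\mmm$ is quadratic, $\mmm(y)\le0$. Here $\nu$ is a nilpotent bracket and the $Q_i$ are derivations of $\nu$. Traces of words in the $R_i$ are invariant under change of basis, so all non-empty words in the $Q_i$ have trace zero. Hence the $Q_i$ generate an associative algebra of nilpotent operators. By Engel's theorem they are simultaneously strictly triangular on each quotient of the lower central series of $\nu$. Therefore the decreasing series
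\[
   W_0:=\ngo,\qquad W_{k+1}:=\nu(\ngo,W_k)+\sum_iQ_iW_k
\]
reaches zero. Let $\Pi$ be the orthogonal projection onto its last non-zero term $W_k$. Since $y\neq0$ we have $k\geq1$, so $W_k$ is spanned by values of $\nu$ and of the $Q_i$. On the other hand $\nu(\ngo,W_k)=0$ and $Q_iW_k=0$. Thus \eqref{eqn_mm} gives
\[
   4\tr\big(\mmm(y)\Pi\big)=|\Pi\circ\nu|^2+\sum_i|\Pi Q_i|^2>0,
\]
contradicting $\mmm(y)\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_core}]
For $\kappa>0$ consider
\[
   \Psi(y):=\tr\exp\big(\kappa(\mmm(y)-D)\big),\qquad y\in\oca .
\]
By Lemma \ref{lem_KN} we may fix $\kappa$ so large that $\inf\Psi<1$. If $\Psi(y)<1$ then $\mmm(y)<D$. By Lemma \ref{lem_bounded}, $\Psi$ therefore attains its minimum at some $y=(\nu,Q_1,\dots,Q_m)$, and $\mmm(y)<D$.

Let $T:=\exp(\kappa(\mmm(y)-D))\in\sca$. The curve $e^{tT}\cdot y$ lies in $\oca$, so by \eqref{eqn_mm}
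\[
   0=\tfrac{d}{dt}\big|_0\Psi(e^{tT}\cdot y)=\kappa\,\tfrac{d}{dt}\big|_0\tr\big(\mmm(e^{tT}\cdot y)\,T\big)=\tfrac\kappa2\,|T\cdot y|^2 .
\]
In particular, the $Q_i$ commute with $T$. They also commute with $D$, hence with $\mmm(y)=D+\kappa^{-1}\log T$.

We conclude with a commutator computation familiar from \cite{Heb98,LL14}. Put $C:=\sum_i[Q_i,Q_i^*]$. Then $\tr(\mmm(y)C)=\sum_i\tr([\mmm(y),Q_i]Q_i^*)=0$. On the other hand $Q_i\cdot\nu=0$, so \eqref{eqn_moment} gives
\[
   \tr\big(\mmm(y)C\big)=\unc\sum_i|Q_i^*\cdot\nu|^2+\unc|C|^2 .
\]
Thus $C=0$, and $\Ric_\nu=\mmm(y)<D$.
\end{proof}

As a first consequence, admissibility depends only on the nilradical and on one diagonalisable derivation.

\begin{corollary}\label{cor_adm}
Let $\ggo$ be a Lie algebra with $\ngo\neq0$, let $Y\in\rg$, and let $D$ be the hyperbolic part of $\ad Y|_\ngo$. The following are equivalent:
\begin{enumerate}[(a)]
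\item $Y$ is admissible;
\item $\ngo$ has an inner product for which $D$ is symmetric and $\Ric_\ngo<D$;
\item $\chi_\fca(D)>0$ for every non-zero filtration $\fca$ of $\ngo$ preserved by $D$.
\end{enumerate}
\end{corollary}

\begin{proof}
A filtration $\fca$ of $\ggo$ is preserved by $D$, and $\chi_\fca(Y)=\chi_\fca(D)$. So (c) implies (a).

Assume (a). Let $\ggo_0$ be the kernel of the hyperbolic part of $\ad Y$ on $\ggo$. As $[Y,\ggo]\subset\ngo$, we have $\ggo=\ggo_0+\ngo$. Choose $R_1,\dots,R_m$ spanning $\ad(\ggo_0)|_\ngo$; they commute with $D$. A filtration of $\ngo$ preserved by the $R_i$ is a filtration of $\ggo$, so Proposition \ref{prop_core} applies with $\K$ trivial. By continuity $\Ric_{q\cdot\mu}<D$ for some $q\in\Zz$. Pulling the inner product back by $q$ gives (b).

Assume (b). Given $\fca$ as in (c), let $T=\diag(d_a)$ with respect to an orthonormal adapted basis. By \eqref{eqn_moment} and \eqref{eqn_deg},
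\[
   \chi_\fca(D)=\tr(DT)>\tr(\Ric_\ngo T)=\unc\sum c_{abc}^2\,(d_c-d_a-d_b)\geq0 .\qedhere
\]
\end{proof}

\section{Homogeneous metrics with negative Ricci curvature}\label{sec_ext}

We now construct the metrics needed for Theorem \ref{thm_groups}. In \S\ref{sec_rankone} and \S\ref{sec_base}, $\ggo$ is stable and $\ngo\neq0$. We fix a Levi factor $\lgo$ with a Cartan decomposition $\lgo=\kg\oplus\pg$, where $\kg$ contains the compact simple factors of $\lgo$. We also fix an abelian subalgebra $\tg\subset\rg$ of elliptic elements which commutes with $\lgo$; the choice $\tg=0$ is allowed. Let $\K\le\Aut(\ggo)$ be the closure of the group generated by $\exp\ad(\kg\oplus\tg)$. It is compact and acts trivially on $\rg/\ngo$. Averaging over $\K$, we obtain from Proposition \ref{prop_gordan} an admissible element $Y$ fixed by $\K$. Then
\[
   \sg:=\RR Y\oplus\ngo
\]
is a $\K$-invariant ideal of $\ggo$.

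\subsection{The ideal $\sg$}\label{sec_rankone}

\begin{proposition}\label{prop_rankone}
There is a $\K$-invariant inner product on $\sg$ with negative Ricci curvature.
\end{proposition}

\begin{proof}
Let $R:=\ad Y|_\ngo$, with hyperbolic part $D$. By Corollary \ref{cor_adm}(c), Proposition \ref{prop_core} applies to $D$, $R$ and $\K|_\ngo$. It provides $(\nu,Q)\in\overline{\Zz\cdot(\mu,R)}$ with $\Ric_\nu<D$ and $Q$ normal. On the eigenspace $\ngo^\lambda$ of $D$, the map $Q$ is a limit of conjugates of $R$, so its eigenvalues have real part $\lambda$. Since $Q$ is normal, $Q^\sym=D$.

By Corollary \ref{cor_trace}, $\tau:=\tr D>0$. Extend the fixed inner product on $\ngo$ to $\RR Y\oplus\ngo$ by $Y\perp\ngo$ and $|Y|^2=\tau$. Consider the Lie bracket given by $\nu$ on $\ngo$ and by $\ad Y|_\ngo=Q$. Its mean curvature vector is $Y$. For $U\in\ngo$, formula \eqref{eqn_ricgroup} gives
\begin{align*}
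   \ric(Y,Y)&=-\tr D^2<0,\\
   \ric(Y,U)&=-\tr(D\circ\ad_\nu U)=0,\\
   \ric(U,U)&=\big\la\big(\Ric_\nu+\tfrac1{2\tau}[Q,Q^*]-Q^\sym\big)U,U\big\ra=\la(\Ric_\nu-D)U,U\ra .
\end{align*}
In the second line we used that $D$ preserves the lower central series of $\nu$, while $\ad_\nu U$ maps each term into the next. Thus $\ric<0$. By continuity the same holds for the bracket defined by $q\cdot(\mu,R)$, for a suitable $q\in\Zz$. This Lie algebra is isomorphic to $\sg$ via $\Id\oplus q$, which commutes with $\K$.
\end{proof}

\subsection{Enlarging the base}\label{sec_base}

Let $\la\cdot,\cdot\ra$ be any inner product on $\sg$ with $\ric_\sg<0$, and let $H\in\sg$ be its mean curvature vector. For $X\in\ggo$ and $U\in\sg$ define
\[
   h_X:=(\ad X|_\sg)^\sym,\qquad \delta(X,U):=\tr(h_Xh_U)-\la h_XH,U\ra .
\]
Up to sign, $\delta(X,\cdot)$ is the divergence of the left-invariant tensor $h_X$. Since $H\perp[\ggo,\sg]$, we also have
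\begin{equation}\label{eqn_delta}
   \delta(X,U)=\tr(h_Xh_U)+\unm\la[H,X],U\ra .
\end{equation}

\begin{lemma}\label{lem_gauge}
The subspace $\cg:=\{X\in\ggo:\delta(X,\sg)=0\}$ is complementary to $\sg$.
\end{lemma}

\begin{proof}
For $0\neq U\in\sg$, \eqref{eqn_delta} and \eqref{eqn_ricgroup} give
\[
   2\,\delta(U,U)\geq|h_U|^2+\la[H,U],U\ra\geq-\ric_\sg(U,U)>0 .
\]
Hence $\delta$ is non-degenerate on $\sg\times\sg$.
\end{proof}

The quotient $\ug:=\ggo/\sg=\lgo\oplus\zg$ is reductive, with centre $\zg=\rg/\sg$. We write $\hat X\in\cg$ for the lift of $X\in\ug$. The subalgebra $\kg\oplus\tg$ meets $\sg$ trivially. Indeed, an elliptic element of $\sg$ has trace zero and so lies in $\ngo$; it is then central, hence zero. We consider two choices of isotropy algebra $\hg$:
\begin{enumerate}[(I)]
\item $\hg:=\kg\oplus\tg$, assuming that $\la\cdot,\cdot\ra$ is $\K$-invariant. We put $\bg:=\pg\oplus\ag$, where $\ag$ is a complement of the image of $\tg$ in $\zg$.
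\item $\hg:=0$ and $\bg:=\ug$.
\end{enumerate}
In case (I), $\cg$ is $\K$-invariant, and it contains $\hg$ because $h_X=0$ for $X\in\hg$. So in both cases $\ggo=\hg\oplus\hat\bg\oplus\sg$ is a reductive decomposition. Let $g_B$ be an $\ad(\hg)$-invariant inner product on $\bg$ with $\bg\cap\lgo\perp\bg\cap\zg$, and let $\ric_B$ be the Ricci tensor of the corresponding homogeneous metric for the pair $(\ug,\hg)$. Identifying $\hat\bg$ with $\bg$, we define on $\hat\bg\oplus\sg$ the canonical variation (cf.~\cite[Ch.~9]{Bes87})
\[
   g_\eps:=\eps^{-2}g_B\oplus\la\cdot,\cdot\ra .
\]

\begin{lemma}\label{lem_limit}
Define $Z\in\bg$ by $g_B(Z,X)=\tr\ad\hat X$. For $X\in\bg$ and $U\in\sg$,
\[
   \lim_{\eps\to0}\ric_{g_\eps}(\hat X+U,\hat X+U)=\ric_B(X,X)-g_B([Z,X]_\bg,X)-|h_{\hat X}|^2+\ric_\sg(U,U).
\]
If $\la\cdot,\cdot\ra$ is $\K$-invariant, then $Z\in\zg$, and the second term vanishes.
\end{lemma}

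\begin{proof}
We use \eqref{eqn_richom} with the orthonormal basis $\{\eps\hat X_i\}\cup\{U_a\}$, where $\{X_i\}$ is $g_B$-orthonormal and $\{U_a\}$ is orthonormal in $\sg$. The mean curvature vector of $g_\eps$ is $H+\eps^2\hat Z$. Since $\sg$ is an ideal, the Killing forms satisfy
\[
   \kf_\ggo(\hat X,\hat X)=\kf_\ug(X,X)+\tr(\ad\hat X|_\sg)^2,\qquad
   \kf_\ggo(\,\cdot\,,U)=\tr\big(\ad(\cdot)|_\sg\,\ad U|_\sg\big).
\]
In $\ric(\hat X,\hat X)$, the $\hat\bg$-components of the brackets $[\hat\bg,\hat\bg]$ enter independently of $\eps$. Together with $\kf_\ug$ they give $\ric_B(X,X)-g_B([Z,X]_\bg,X)$, as $\ug$ is unimodular. The $\sg$-components of these brackets contribute $O(\eps^2)$. The remaining terms are
\[
   -\unm\big|\ad\hat X|_\sg\big|^2-\unm\tr(\ad\hat X|_\sg)^2=-|h_{\hat X}|^2 .
\]
In $\ric(U,U)$ and $\ric(\hat X,U)$, every term containing some $\eps\hat X_i$ or $\eps^2\hat Z$ is $O(\eps^2)$. Hence $\ric(U,U)=\ric_\sg(U,U)+O(\eps^2)$ and, by \eqref{eqn_delta},
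\[
   \ric(\hat X,U)=-\tr(h_{\hat X}h_U)-\unm\la[H,\hat X],U\ra+O(\eps^2)=-\delta(\hat X,U)+O(\eps^2)=O(\eps^2).
\]
This proves the formula.

If $\la\cdot,\cdot\ra$ is $\K$-invariant, then $X\mapsto\tr\ad\hat X$ is a $\K$-invariant linear form on $\lgo$. It vanishes on $\pg=[\kg,\pg]$, and also on $\kg$, where $\hat X=X$. Thus $Z\in\zg$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm_groups}]
Clearly (ii) implies (i), and (i) implies (iii) by Theorem \ref{thm_nec}. Assume (iii). If $\ggo$ is semisimple, the associated symmetric space of non-compact type proves (ii). So let $\ngo\neq0$.

Choose $\tg\subset\rg$ of maximal dimension among the abelian subalgebras consisting of elliptic elements. Since $\tg$ acts semisimply and $[\tg,\ggo]\subset\ngo$, its centraliser maps onto $\ggo/\rg$, and hence contains a Levi factor $\lgo$. We are now in the above setting. Endow $\sg$ with the inner product of Proposition \ref{prop_rankone} and consider case (I), with $g_B|_\pg$ the Killing form of $\lgo$. Then $\ric_B$ is negative semi-definite, with kernel $\ag$. By Lemma \ref{lem_limit}, $g_\eps$ has negative Ricci curvature for small $\eps$, provided that
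\begin{equation}\label{eqn_hnonzero}
   h_{\hat A}\neq0\qquad\text{for all }0\neq A\in\ag .
\end{equation}

Suppose that $h_{\hat A}=0$. Then $\ad\hat A$ is skew-symmetric on $\sg$, and it is zero on $\ggo/\sg$ because $\hat A\in\rg$. So its nilpotent part $N$ is a derivation of $\ggo$ which vanishes on $\sg$ and takes values in $\sg$. For $X\in\ggo$ and $U\in\sg$ we get
\[
   [NX,U]=N[X,U]-[X,NU]=0 .
\]
As $\ric_\sg<0$, the centre of $\sg$ is trivial by Lemma \ref{lem_free}. Hence $N=0$, and $\hat A$ is elliptic. Moreover, $\K$ fixes $A$ and preserves $\cg$, so it fixes $\hat A$. Thus $\hat A$ commutes with $\tg$, and $\tg\oplus\RR\hat A$ contradicts the maximality of $\tg$. This proves \eqref{eqn_hnonzero}.

Let $\tilde\G=\tilde\Ll\ltimes\tilde\Rr$ be the simply-connected group with Lie algebra $\ggo$. Let $\tilde\K\le\tilde\Ll$ and $\tilde\T\le\tilde\Rr$ be the connected subgroups with Lie algebras $\kg$ and $\tg$, and put $\Hh:=\tilde\K\tilde\T$. These subgroups are closed, and $\tilde\G/\Hh$ is a fibre bundle with base $\tilde\Ll/\tilde\K$ and fibre $\tilde\Rr/\tilde\T$. Both are diffeomorphic to Euclidean spaces, hence so is $\tilde\G/\Hh$. The inner product $g_\eps$ defines a $\tilde\G$-invariant metric on it.

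Finally, an ideal of $\ggo$ contained in $\hg$ meets $\ngo$ trivially. Its intersection with $\rg$ is then central, hence zero. So the ideal is compact semisimple, and it vanishes by (iii). Therefore the kernel of the action is discrete, and dividing by it gives (ii).
\end{proof}

\begin{remark}\label{rem_proper}
The isotropy group of the effective action just constructed is isomorphic to $\Ad(\Hh)$. The action is therefore proper whenever $\exp(\ad\tg)$ is closed, for instance if $\rg$ contains no non-zero elliptic elements. In the situation of Theorem \ref{thm_leftinv} one even has a free and proper action.
\end{remark}

\section{Left-invariant metrics}\label{sec_left}

Theorem \ref{thm_leftinv} follows from two independent statements. The first reduces it to the Levi factor, and the second deals with split semisimple groups.

\begin{proposition}\label{prop_levi}
Suppose that a Levi factor $\lgo$ of $\ggo$ is zero, or admits an inner product with negative Ricci curvature. Then $\ggo$ admits an inner product with negative Ricci curvature if and only if it is stable.
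\end{proposition}

\begin{proof}
Necessity follows from Theorem \ref{thm_nec}, applied to the action of the group on itself. Conversely, let $\ggo$ be stable; we may assume $\ngo\neq0$. We use case (II) of \S\ref{sec_base}, with $\tg=0$ and with $g_B|_\lgo$ of negative Ricci curvature. For an inner product on $\sg$ with $\ric_\sg<0$, consider the quadratic form
\[
   P(X):=\ric_B(X,X)-g_B([Z,X],X),\qquad X\in\ug=\lgo\oplus\zg .
\]
It only depends on the $\lgo$-component of $X$. By Lemma \ref{lem_limit}, it is negative definite on $\lgo$ for the $\K$-invariant inner product of Proposition \ref{prop_rankone}. Since $\cg$, and with it $Z$, depends continuously on the inner product, both this property and $\ric_\sg<0$ persist for nearby inner products. By Lemma \ref{lem_limit} it is now enough to find a nearby inner product such that $h_X\neq0$ for all $X\in\rg\setminus\ngo$.

The radical acts on $V:=\ngo/[\ngo,\ngo]$ through the abelian algebra $\rg/\ngo$. For each of its weights $\lambda_j:\rg\to\CC$ choose a common eigenvector $w_j\in V\otimes\CC$. An inner product on $\sg$ induces one on $V$, whose complex bilinear extension we call $b$. The conditions $b(w_j,w_j)\neq0$ hold for a dense set of inner products on $\sg$, so we may assume them. If $X\in\rg$ and $h_X=0$, then $X$ acts skew-symmetrically on $V$, and
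\[
   0=b(X\cdot w_j,w_j)=\lambda_j(X)\,b(w_j,w_j)\qquad\text{for all }j .
\]
Thus $X$ acts nilpotently on $V$, hence on $\ngo$ and on $\ggo$. So $X\in\ngo$, as required.
\end{proof}

The examples in \cite{LD82,DLM84} are built from the root space decomposition. We use it too, but a limiting argument allows us to treat all root systems at once.

\begin{proposition}\label{prop_split}
Every split semisimple Lie algebra $\lgo$ of rank at least two admits an inner product with negative Ricci curvature.
\end{proposition}

\begin{proof}
Let $\theta$ be a Cartan involution, $\kf$ the Killing form, and $\la\cdot,\cdot\ra:=-\kf(\cdot,\theta\,\cdot)$. Let $\ag$ be a maximal abelian subspace of the $(-1)$-eigenspace of $\theta$. As $\lgo$ is split, $\lgo=\ag\oplus\bigoplus_\alpha\lgo_\alpha$, the sum running over the roots. Since $\dim\ag\geq2$, there is a unit vector $A\in\ag$ such that no root vanishes on $A$, and no root vanishes identically on $\ag':=\ag\cap A^\perp$. Put
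\[
   W:=A^\perp=\ag'\oplus\bigoplus_\alpha\lgo_\alpha,\qquad D:=\ad A|_W .
\]
The maps $D$ and $\theta|_W$ are symmetric and anticommute. Define a symmetric endomorphism $T$ of $W$ by $T:=0$ on $\ag'$ and $T:=-\unc\,\theta D^{-2}$ on $\bigoplus\lgo_\alpha$. Then
\begin{equation}\label{eqn_cancel}
   [D,[D,T]]=4D^2T=-\theta\quad\text{on }\bigoplus_\alpha\lgo_\alpha,\qquad [D,[D,T]]=0\quad\text{on }\ag' .
\end{equation}
Consider the inner product $g_\eps$ with
\[
   g_\eps(A,A)=\eps,\qquad g_\eps(A,W)=0,\qquad g_\eps|_W=\la e^{\eps T}\cdot,\cdot\ra .
\]
We compute the limit of its Ricci tensor as $\eps\to0$. Notice that $\lgo$ is unimodular.

Let $X\in W$. In \eqref{eqn_richom}, the terms containing the unit vector $A/\sqrt\eps$ add up to
\[
   \tfrac1{2\eps}\big\la\big(e^{\eps T}De^{-\eps T}De^{\eps T}-De^{\eps T}D\big)X,X\big\ra=\unm\big\la[D,[D,T]]X,X\big\ra+O(\eps).
\]
The Killing form contributes $\unm\la\theta X,X\ra$. By \eqref{eqn_cancel}, the sum of these two contributions tends to $-\unm|X_{\ag'}|^2$. The remaining terms tend to
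\[
   -\unm\sum_i\big|[X,e_i]_W\big|^2+\unc\sum_{i,j}\la[e_i,e_j],X\ra^2 ,
\]
where $\{e_i\}$ is an orthonormal basis of $W$, which we choose to consist of eigenvectors of $\theta$. Invariance of $\kf$ gives $\la[e_i,e_j],X\ra=\la[X,\theta e_i],e_j\ra$. So the last expression equals $-\unc\,Q(X)$, where $Q(X):=\sum_i|[X,e_i]_W|^2$.

The form $Q$ is positive definite on $W$. Indeed, $Q(X)=0$ means $[X,W]\subset\RR A$. Then $[X,\ag']=0$, which forces $X\in\ag'$ by the choice of $A$. Next, $[X,\lgo_\alpha]=0$ for all $\alpha$, so $X=0$.

For the other entries we use \eqref{eqn_ricgroup}. The map $\ad A$ kills $A$ and preserves $W$. Moreover, $g_\eps([\cdot,\cdot],A)$ is $O(\eps)$ on $W\times W$ and zero on $\RR A\times W$. Hence
\[
   \ric(A,A)\to-\tr D^2=-1,\qquad \ric(A,X)\to-\tr(\ad A\circ\ad X)=-\kf(A,X)=0 .
\]
Altogether,
\[
   \lim_{\eps\to0}\ric_{g_\eps}(sA+X,sA+X)=-s^2-\unm|X_{\ag'}|^2-\unc\,Q(X).
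\]
This form is negative definite, hence so is $\ric_{g_\eps}$ for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_leftinv}]
The only split semisimple Lie algebra of rank one is $\slg_2(\RR)$. So the theorem follows from Propositions \ref{prop_levi} and \ref{prop_split}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cone}]
The nilradical of $\dg\ltimes\ngo$ is $\ngo$. Let $\cca(\ngo)$ be the set of those $D\in\dg$ which are admissible in $\dg\ltimes\ngo$. It is an open convex polyhedral cone by Proposition \ref{prop_gordan}. By Corollary \ref{cor_adm}, it consists of the $D\in\dg$ satisfying condition (b) there. That condition is invariant under conjugation by $\Aut(\ngo)$, and every $\RR$-diagonalisable derivation is conjugate to an element of $\dg$. Thus $Y\in\ggo$ is admissible if and only if the hyperbolic part of $\ad Y|_\ngo$ is conjugate to an element of $\cca(\ngo)$. Now apply Proposition \ref{prop_gordan} and Theorem \ref{thm_leftinv}.
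\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_actions}]
The group $\G$ is contractible and has no non-trivial compact subgroups. Hence it acts freely, and $M$ is equivariantly diffeomorphic to $\G\times B$ for a closed manifold $B$ with $\dim B\geq3$. By \cite{Loh94}, $B$ has a metric with negative Ricci curvature. If $\ggo$ is stable, we take the product with a metric from Theorem \ref{thm_leftinv}. The converse is Theorem \ref{thm_nec}.
\end{proof}

\begin{example}
Suppose that the weight spaces of $\dg$ in $\ngo$ are lines $\RR e_a$, with weights $\lambda_a$. Then $\{e_a\}$ is adapted to every filtration of $\dg\ltimes\ngo$. So $D\in\cca(\ngo)$ if and only if $\sum_ad_a\lambda_a(D)>0$ for all non-zero vectors $(d_a)$ with non-negative entries satisfying \eqref{eqn_deg}.

For the Heisenberg algebra, with $[e_i,e_i']=e_0$, the constraints are $d_0\geq d_i+d_i'$. The condition then says that $\lambda_0(D)$ plus the sum of all negative eigenvalues of $D$ on $\ngo/\RR e_0$ is positive. This is the criterion found in \cite{NN15}.
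\end{example}

\appendix

\section{Curvature formulas and some Lie theory}\label{app}

Let $\ggo=\hg\oplus\mg$ be a reductive decomposition, and let $\{e_i\}$ be an orthonormal basis for an invariant inner product on $\mg$. The \emph{mean curvature vector} $H\in\mg$ is defined by $\la H,X\ra=\tr\ad X$. By \cite[7.38]{Bes87}, the Ricci tensor of the corresponding homogeneous metric is
\begin{equation}\label{eqn_richom}
\begin{split}
   \ric(X,X)={}&-\unm\sum_i\big|[X,e_i]_\mg\big|^2-\unm\kf_\ggo(X,X)\\
   &+\unc\sum_{i,j}\la[e_i,e_j]_\mg,X\ra^2-\la[H,X]_\mg,X\ra ,
\end{split}
\end{equation}
where $\kf_\ggo$ is the Killing form. For $\hg=0$ this becomes
\begin{equation}\label{eqn_ricgroup}
   \ric(X,X)=-\big|(\ad X)^\sym\big|^2+\unc\sum_{i,j}\la[e_i,e_j],X\ra^2-\la[H,X],X\ra .
\end{equation}
For a nilpotent bracket $\nu$, both $H$ and the Killing form vanish, and \eqref{eqn_richom} is equivalent to the moment map identity (cf.~\cite{Lau10})
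\begin{equation}\label{eqn_moment}
   \tr(\Ric_\nu T)=\unc\la T\cdot\nu,\nu\ra,\qquad T\cdot\nu:=T\nu(\cdot,\cdot)-\nu(T\cdot,\cdot)-\nu(\cdot,T\cdot).
\end{equation}
Here $|\nu|^2=\sum_{i,j}|\nu(e_i,e_j)|^2$, the sum running over ordered pairs.

We have used the following standard facts. One has $[\ggo,\rg]\subset\ngo$, and $\ngo$ consists of the $X\in\rg$ for which $\ad X$ is nilpotent. An element $X\in\ggo$ is called \emph{elliptic} if $\ad X$ is semisimple with purely imaginary eigenvalues. The \emph{hyperbolic part} of a real endomorphism $E$ acts as $\operatorname{Re}\lambda$ on the generalised eigenspace of each eigenvalue $\lambda$. It is a real polynomial in $E$ without constant term, and it has the same trace as $E$ on every $E$-invariant subspace. The hyperbolic and nilpotent parts of a derivation are derivations. The maximal abelian algebras of $\RR$-diagonalisable derivations of $\ngo$ are the Lie algebras of the maximal split tori of the real algebraic group $\Aut(\ngo)$, so they are all conjugate. Finally, a connected subgroup of a simply-connected solvable Lie group is closed, and the quotient is diffeomorphic to a Euclidean space.

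\begin{thebibliography}{DLM84}

\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem[Boc46]{Boc46} S.~Bochner, \emph{Vector fields and Ricci curvature}, Bull. Amer. Math. Soc. \textbf{52} (1946), 776--797.

\bibitem[BL18]{BL18} C.~B\"ohm and R.~A. Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. \textbf{212} (2018), 461--529.

\bibitem[BL23a]{BL23a} C.~B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023), 591--651.

\bibitem[BL23b]{BL23b} C.~B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with unimodular isometry group}, arXiv:2307.13235.

\bibitem[DL19]{DL19} J.~Der\'e and J.~Lauret, \emph{On Ricci negative solvmanifolds and their nilradicals}, Math. Nachr. \textbf{292} (2019), 1462--1481.

\bibitem[Dot88]{Dot88} I.~Dotti Miatello, \emph{Transitive group actions and Ricci curvature properties}, Michigan Math. J. \textbf{35} (1988), 427--434.

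\bibitem[DLM84]{DLM84} I.~Dotti, M.~L. Leite and R.~Miatello, \emph{Negative Ricci curvature on complex simple Lie groups}, Geom. Dedicata \textbf{17} (1984), 207--218.

\bibitem[Gut22]{Gut22} V.~Guti\'errez, \emph{On Ricci negative derivations}, Adv. Geom. \textbf{22} (2022).

\bibitem[Heb98]{Heb98} J.~Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. \textbf{133} (1998), 279--352.

\bibitem[Hei74]{Hei74} E.~Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. \textbf{211} (1974), 23--34.

\bibitem[KN79]{KN79} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.

\bibitem[Kir84]{Kir84} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[LL14]{LL14} R.~Lafuente and J.~Lauret, \emph{Structure of homogeneous Ricci solitons and the Alekseevskii conjecture}, J. Differential Geom. \textbf{98} (2014), 315--347.

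\bibitem[Lau10]{Lau10} J.~Lauret, \emph{Einstein solvmanifolds are standard}, Ann. of Math. \textbf{172} (2010), 1859--1877.

\bibitem[LW22]{LW22} J.~Lauret and C.~Will, \emph{On Ricci negative Lie groups}, in: Geometry, Lie Theory and Applications, Abel Symposia \textbf{16}, Springer, 2022.

\bibitem[LD82]{LD82} M.~L. Leite and I.~Dotti de Miatello, \emph{Metrics of negative Ricci curvature on $\mathrm{SL}(n,\RR)$, $n\geq3$}, J. Differential Geom. \textbf{17} (1982), 635--641.

\bibitem[Loh94]{Loh94} J.~Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. \textbf{140} (1994), 655--683.

\bibitem[MW26]{MW26} M.~Martinez Wagner, \emph{A splitting theorem for Einstein manifolds with symmetries}, arXiv:2611.09257.

\bibitem[Mil76]{Mil76} J.~Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. \textbf{21} (1976), 293--329.

\bibitem[Nes84]{Nes84} L.~Ness, \emph{A stratification of the null cone via the moment map}, Amer. J. Math. \textbf{106} (1984), 1281--1329.

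\bibitem[Nik16]{Nik16} Y.~Nikolayevsky, \emph{Solvable extensions of negative Ricci curvature of filiform Lie groups}, Math. Nachr. \textbf{289} (2016), 321--331.

\bibitem[NN15]{NN15} Y.~Nikolayevsky and Yu.~G. Nikonorov, \emph{On solvable Lie groups of negative Ricci curvature}, Math. Z. \textbf{280} (2015), 1--16.

\bibitem[Wil17]{Wil17} C.~Will, \emph{Negative Ricci curvature on some non-solvable Lie groups}, Geom. Dedicata \textbf{186} (2017), 181--195.

\end{thebibliography}

\end{document}
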